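\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\wt}{\widetilde}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\HS}{\mathrm{HS}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
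\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Edge universality for random regular graphs of every degree]
{Switchings and edge universality\\for random regular graphs of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Second eigenvalue, random regular graph, Tracy--Widom law, Ramanujan graph, switching, loop equations}
\subjclass[2020]{05C80, 60B20}

\begin{abstract}
We show that the extreme nontrivial eigenvalues of a uniform random $d$-regular graph on $n$ vertices have Tracy--Widom fluctuations for every sequence of degrees $3\le d\le n-4$, as conjectured by He. Up to complementation, this was known for fixed $d$, for $n^{\eps}\le d\le n^{1/3-\eps}$, and for $n^{2/3+\eps}\le d\le n/2$. We close both gaps with one argument, which applies whenever $d\to\infty$ and $d=o(n)$. It follows that for growing $d\le n/2$ the graph is Ramanujan with probability $F_1(d/n^{1/3})^2+o(1)$, where $F_1$ is the Tracy--Widom distribution function. The main step is a variance bound for the entries of the resolvent, obtained from a single switching. With it we verify the loop equations that Bourgade and Huang showed to characterize the Airy process.
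\end{abstract}

\maketitle

\section{Introduction}

Choose a graph uniformly from the simple $d$-regular graphs on $n$ vertices, and let $d=\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of its adjacency matrix $A$. The expansion of the graph is governed by $\lambda(A)=\max(\lambda_2,-\lambda_n)$, and the graph is called \emph{Ramanujan} if $\lambda(A)\le2\sqrt{d-1}$. For fixed $d$, Friedman \cite{Friedman} proved Alon's conjecture that $\lambda(A)\le 2\sqrt{d-1}+o(1)$ with high probability. For growing $d$, Cook, Goldstein and Johnson \cite{CGJ} proved that $\lambda(A)=O(\sqrt d)$ with probability $1-n^{-K}$ when $d=O(n^{2/3})$, and Tikhomirov and Youssef \cite{TY} obtained the same order of magnitude up to $d=n/2$. Vu's conjecture that $\lambda(A)=(2+o(1))\sqrt{d(1-d/n)}$ was then settled by the combined work of Bauerschmidt, Huang, Knowles and Yau \cite{BHKY}, Sarid \cite{Sarid}, and He \cite{He}.

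The remaining question raised in \cite{CGJ} concerns the fluctuations of the extreme eigenvalues, which simulations \cite{MNS} suggest are those of the Gaussian Orthogonal Ensemble (GOE). This has been proved in three separate ranges. Huang, McKenzie and Yau \cite{HMY} treat fixed $d\ge3$. Huang and Yau \cite{HY}, extending \cite{BHKY}, treat $n^\eps\le d\le n^{1/3-\eps}$. He \cite{He} treats $n^{2/3+\eps}\le d\le n/2$, and conjectures that the result holds for all $3\le d\le n-4$. This leaves open the degrees that grow more slowly than any power of $n$, and those from $n^{1/3-o(1)}$ to $n^{2/3+o(1)}$. Our main result covers all degrees.

To state it, put
\[
p=\frac{d}{n-1},\qquad D=d(1-p),\qquad q=\sqrt{D-1},\qquad \cA=\frac{D(D-1)}{(D-2)^2},
\]
and rescale the eigenvalues at the two edges by
\[
\ell_a^+=(\cA n)^{2/3}\Bigl(\frac{\lambda_{a+1}+p}{q}-2\Bigr),\qquad
\ell_a^-=(\cA n)^{2/3}\Bigl(-\frac{\lambda_{n+1-a}+p}{q}-2\Bigr).
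\]
Let $\chi_1>\chi_2>\cdots$ be the $\mathrm{Airy}_1$ point process, the limit of the largest GOE eigenvalues. The distribution function of $\chi_1$ is the Tracy--Widom law $F_1$.

\begin{thm}\label{thm:main}
Let $d=d(n)$ be any sequence with $3\le d\le n-4$, and let $n\to\infty$ with $nd$ even. For every fixed $k$, each of the vectors $(\ell_1^+,\dots,\ell_k^+)$ and $(\ell_1^-,\dots,\ell_k^-)$ converges in distribution to $(\chi_1,\dots,\chi_k)$.
\end{thm}

We quote the cases of fixed $d$ and of $d$ comparable to $n$ from \cite{HMY} and \cite{He}. The contribution of this paper is everything in between.

\begin{thm}\label{thm:growing}
Suppose that $d\to\infty$, at any rate, and that $d=o(n)$.
\begin{enumerate}[(a)]
\item For every fixed $k$, the vectors $(\ell_a^+)_{a\le k}$ and $(\ell_a^-)_{a\le k}$ converge jointly in distribution to two independent copies of $(\chi_a)_{a\le k}$.
\item For every $K>0$ there is a constant $C$ such that for all large $n$ and all $t\ge1$,
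\[
\P\bigl[\max(\ell_1^+,\ell_1^-)\ge t\bigr]\le C\bigl(t^{-K}+n^{-K}\bigr).
\]
\end{enumerate}
\end{thm}

Part (b) replaces the bound $O(\sqrt d)$ of \cite{CGJ} by $2q(1+n^{-2/3+\eps})+p$, with the same failure probability $n^{-K}$. We also find the probability of being Ramanujan. He \cite[Conjecture~1.6]{He} predicted a transition at $d\approx n^{1/3}$, which lies in one of the two gaps.

\begin{cor}\label{cor:ramanujan}
If $d\to\infty$ and $d\le n/2$, then
\[
\P\bigl[\lambda(A)\le2\sqrt{d-1}\,\bigr]=F_1\bigl(d/n^{1/3}\bigr)^2+o(1).
\]
If moreover $d\ge n^{1/3+\eps}$ for a fixed $\eps>0$, this probability is $1-O(n^{-K})$ for every $K$.
\end{cor}

\begin{rmk}
For fixed $d$ the corresponding value $F_1(0)^2\approx0.69$ is given in \cite[Corollary~1.3]{HMY}. The normalization in \cite[Conjecture~1.5]{He} uses $(d-1)(n-d-2)/n$, which equals $q^2(1+O(1/n))$. Theorem~\ref{thm:main} proves that conjecture with no additional shift, once the scale factor $\cA^{2/3}$ of \cite{HMY} is included. This factor tends to $1$ when $\min(d,n-d)\to\infty$.
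\end{rmk}

Like all of the earlier work on fluctuations, we study the resolvent through switchings, a method that goes back to \cite{BKY}. At the edge, the self-consistent equation for the trace of the resolvent is needed to within $o(n^{-2/3})$. The papers \cite{BHKY,HY} reach this accuracy by expanding in powers of $d^{-1/2}$, and \cite{HMY} does so by iterated resampling of large neighborhoods. We instead center the entries of the resolvent at two empirical averages, one for vertices and one for edges, and use the exact effect of one switching. The terms linear in the centered entries then average out, and all other errors are controlled by their variance. The same switching shows that this variance is no larger than for the GOE. So every error is smaller than the main terms by a factor that tends to zero as soon as $d\to\infty$ and $d/n\to0$. This argument needs the entries of the resolvent to be bounded. The known local laws require $d$ to be fixed \cite{BHY,HY2} or at least polylogarithmic \cite{BKY}, so we also prove such a bound for slowly growing $d$.

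Several ingredients are borrowed. Integration by parts through a simple switching is from \cite{BHKY,He}, and centering at the values for a regular tree is in the spirit of \cite{BHY,HY}. The exact resolvent identity for one switching is also used in \cite{HHW}, for the bulk at fixed degree. Our moment bound follows the pattern of \cite{LS,BMP}. Loop equations were first derived for regular graphs in \cite{HMY}. To identify the limit we rely on the theorem of Bourgade and Huang \cite{BH} that these equations characterize the Airy process. They applied their criterion to regular graphs in the bulk, and at the edge for fixed $d$.

\subsection{Organization of the paper}
Section~\ref{sec:high} states the loop equations as Proposition~\ref{prop:loop} and deduces the results above from it and from Theorem~\ref{thm:growing}(b). Section~\ref{sec:switch} computes the effect of a switching. Section~\ref{sec:two} proves the self-consistent equation and the variance bound. We use these twice: crudely in Section~\ref{sec:apriori}, to bound the entries of the resolvent, and sharply in Section~\ref{sec:edge}, to prove Theorem~\ref{thm:growing}(b) and Proposition~\ref{prop:loop}.

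\subsection{Notations, definitions, and facts}
Except in the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:ramanujan}, we assume that $d\to\infty$, that $d=o(n)$, and that $n$ is large. We write $a\lesssim b$ for $a=O(b)$. Implied constants may depend on parameters declared fixed, and on nothing else.

Let $J$ be the all-ones matrix, $\1$ the all-ones vector, $\bar A=J-I-A$, and $\bar d=n-1-d$. Define
\[
H=q^{-1}\bigl(A-p(J-I)\bigr).
\]
Then $H\1=0$, and the other eigenvalues of $H$ are $(\lambda_a+p)/q$ for $a\ge2$. For $z\notin\RR$ we write $\eta=|\im z|$ and
\[
G=(H-z)^{-1},\qquad m=\frac1n\tr G,\qquad \Lambda=\max_{x,y}|G_{xy}|,\qquad \Psi=\frac1n\|G\|_{\HS}.
\]
We often use $G\1=-\1/z$ and the Ward identity
\begin{equation}\label{eq:ward}
\sum_y|G_{xy}|^2=\frac{|\im G_{xx}|}{\eta},\qquad\text{so that}\qquad \frac{|m'(z)|}{n}\le\Psi^2=\frac{|\im m|}{n\eta}.
\end{equation}
The spectral parameter will lie in
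\[
\cD_L=\{z:\ 1\le|\re z|\le L,\ n^{-9/10}\le\eta\le1\}
\]
for a fixed $L$. Finally, for every $K$ there is an $L$ such that
\begin{equation}\label{eq:norm}
\P[\|H\|>L]\le n^{-K}.
\end{equation}
For $d\le n^{2/3}$ this is \cite[Theorem~1.1]{CGJ}. For larger $d$ it follows from Markov's inequality and \cite[Theorem~1.2]{Sarid}, which states that $\E\tr(qH)^k\le n^{O(1)}(4np(1-p))^{k/2}$ for even $k$ with $\log n\ll k\ll d^{1/10}$, provided that $d/n$ is at most a small constant.

\section{Edge universality from loop equations}\label{sec:high}

\subsection{The loop equations}
For a function $s$ holomorphic on $\CC\setminus\RR$ and points $w_1,\dots,w_r\in\CC\setminus\RR$, let
\[
\cL_r(s)=\bigl(s(w_1)^2-w_1+s'(w_1)\bigr)\prod_{t=2}^rs(w_t)
+2\sum_{t=2}^r\partial_{w_t}\frac{s(w_1)-s(w_t)}{w_1-w_t}\prod_{u\ne1,t}s(w_u).
\]
The following is a special case of \cite[Theorem~1.12]{BH}, with $\beta=1$.

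\begin{thm}[Bourgade and Huang]\label{thm:BH}
Let $\nu_n$ be a random configuration of $n$ points in $\RR$, let $c_n\in\RR$, and let $s_n(w)=c_n+\int(x-w)^{-1}\,d\nu_n(x)$. Suppose that $\E\cL_r(s_n)\to0$ for every $r\ge1$, uniformly for $w_1,\dots,w_r$ in compact subsets of $\CC\setminus\RR$. Then $\nu_n$ converges in distribution, in the vague topology, to the $\mathrm{Airy}_1$ process.
\end{thm}

For a sign $\vs=\pm$, let $\nu^\vs$ consist of the points $n^{2/3}(\vs h-2)$, where $h$ runs over the eigenvalues of $H$. With $z=\vs(2+wn^{-2/3})$, define
\[
s^\vs(w)=n^{1/3}\Bigl(\vs m(z)+\frac{D-1}{D-2}\Bigr)=n^{1/3}\frac{D-1}{D-2}+\int\frac{d\nu^\vs(x)}{x-w}.
\]
To obtain independence of the two edges, we prove the loop equations at one edge with a weight that depends on the other.

\begin{prop}\label{prop:loop}
Fix $\vs$, a real number $\theta$, and a finite real linear combination $g$ of functions $x\mapsto\im(x-w')^{-1}$ with $\im w'>0$. Let $\phi=2+\cos\bigl(\theta+\int g\,d\nu^{-\vs}\bigr)$. Then for every $r\ge1$ we have $\E[\phi\,\cL_r(s^\vs)]\to0$, uniformly for $w_1,\dots,w_r$ in compact subsets of $\CC\setminus\RR$. Moreover, $\E\im s^\vs(\ii)=O(1)$.
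\end{prop}

\subsection{High level proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:growing}(a)]
Taking $g=0$ in Proposition~\ref{prop:loop} and applying Theorem~\ref{thm:BH}, we see that $\nu^+$ and $\nu^-$ each converge to the $\mathrm{Airy}_1$ process. Since $1\le\phi\le3$, Theorem~\ref{thm:BH} also applies to $\nu^+$ under the probability measure $\phi\,d\P/\E\phi$, and it gives the same limit. Using $\theta=0$ and $\theta=-\pi/2$, we conclude that for every $f\in C_c(\RR)$,
\begin{equation}\label{eq:indep}
\E\,e^{\ii\int f\,d\nu^++\ii\int g\,d\nu^-}-\E\,e^{\ii\int f\,d\nu^+}\,\E\,e^{\ii\int g\,d\nu^-}\longrightarrow0 .
\end{equation}
Any function in $C_c(\RR)$ is a limit of such functions $g$ in the norm $\sup_x(1+x^2)|g(x)|$: convolve with a narrow Poisson kernel and take Riemann sums. As $\E\int(1+x^2)^{-1}d\nu^-=\E\im s^-(\ii)$ is bounded, \eqref{eq:indep} extends to all $g\in C_c(\RR)$. Hence $(\nu^+,\nu^-)$ converges to a pair of independent $\mathrm{Airy}_1$ processes. By part (b), no points escape to $+\infty$, so the $k$ largest points converge as well. Finally, $\cA\to1$.
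\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Passing to the complement graph preserves $D$ and replaces $H$ by $-H$, so we may assume that $d\le n/2$. Every subsequence has a further subsequence of one of three kinds.

If $d$ is constant, \cite[Theorem~1.2]{HMY} gives the theorem with $(p,D)$ replaced by $(0,d)$. If $d\ge n^{3/4}$, \cite[Theorem~1.3]{He} gives it with $(p,q,\cA)$ replaced by $(d/n,\sqrt{d(n-d)/n},1)$. In both cases the replacement changes $\ell_a^\pm$ by $o(1)$ in probability. If $d\to\infty$ and $d\le n^{3/4}$, we apply Theorem~\ref{thm:growing}(a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ramanujan}]
The graph is Ramanujan if and only if $\ell_1^+\le t_+$ and $\ell_1^-\le t_-$, where
\[
t_\pm=(\cA n)^{2/3}\Bigl(\frac{2\sqrt{d-1}\pm p}{q}-2\Bigr).
\]
Since $q^2=d-1-dp$, we have $t_\pm\ge(1-o(1))d/n^{1/3}$, with asymptotic equality if $d=o(n)$. We may assume that $d/n^{1/3}$ converges in $[0,\infty]$. The first claim follows from Theorem~\ref{thm:growing}(a) if the limit is finite, and from Theorem~\ref{thm:main} otherwise. For $d\le n^{3/4}$ the second claim follows from Theorem~\ref{thm:growing}(b). For larger $d$ it follows from \cite[Theorem~1.1]{He}, by which $\ell_1^\pm=O(n^{\eps/2})$ with probability $1-O(n^{-K})$.
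\end{proof}

\section{Switchings for random regular graphs}\label{sec:switch}

In this section and the next, $L$ and $M$ are fixed and $z\in\cD_L$. We write $\Omega_M$ for the event that $\|H\|\le M$ and $\Lambda\le M$.

\subsection{Frames and switchings}
A \emph{frame} is a tuple $U=(i,k,j,l)$ with $A_{ik}=A_{jl}=1$. Let $\mu(f)$ be the average of $f$ over the $n^2d^2$ frames. Under $\mu$, the directed edges $(i,k)$ and $(j,l)$ are independent, and each of the four vertices is uniform. A frame is a \emph{switching} if $\bar A_{ij}=\bar A_{kl}=1$, which forces its vertices to be distinct. In that case, let $\wt A$ be the result of replacing the edges $ik,jl$ by $ij,kl$. For a function $F$ of the graph, write $\wt F=F(\wt A)$ and $\Delta F=\wt F-F$. Put
\[
\av f=\frac1{d^2\bar d^{\,2}}\sum_{U\text{ a switching}}f(U)=(1+O(p))\,\mu\bigl(f\1_{\{U\text{ a switching}\}}\bigr).
\]
The tuple $\wt U=(i,j,k,l)$ is a switching for $\wt A$, and it leads back to $A$. As $A$ is uniform, this involution gives
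\begin{equation}\label{eq:exchange}
\E\av{f(A,U)}=\E\av{f(\wt A,\wt U)}
\end{equation}
for every $f$.

We index $4\times4$ matrices by the positions $i,k,j,l$ of $U$, and we let $G_U$ be the corresponding block of $G$. Let $\sigma$ and $\tau$ be the permutation matrices of $(i\,k)(j\,l)$ and $(i\,j)(k\,l)$. They commute, and relabeling $U$ by either one preserves both $\mu$ and $\av\cdot$. Let $\xi=\tau-\sigma$. For a switching, we extend $\xi$ by zeros to an $n\times n$ matrix, so that $\wt H=H+\xi/q$.

The two central quantities are
\[
\gamma=\frac{q(1+zm)}{D}\qquad\text{and}\qquad P=q\gamma+m^2-\gamma^2.
\]
The equation $P=0$ is the one satisfied by the Stieltjes transform of the Kesten--McKay law of degree $D$, and $\gamma$ plays the role of a resolvent entry on an edge. We center $G_U$ by setting
\[
\delta=G_U-(mI+\gamma\sigma).
\]
Thus $\delta_{ii}=G_{ii}-m$ and $\delta_{ik}=G_{ik}-\gamma$. The \emph{cross entries} $\delta_{xy}=G_{xy}$, with $x\in\{i,k\}$ and $y\in\{j,l\}$, are not centered, and they satisfy $\mu(|G_{xy}|^2)=\Psi^2$. Define
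\begin{gather*}
\rho=\max_{x,y\in U}|\delta_{xy}|,\qquad \iota=\max_{x\in U}|\im G_{xx}|,\qquad Y=\rho+|P|+\frac{\iota}{n\eta},\\
\Gamma_1=\mu(|\delta_{ii}|^2),\qquad\Gamma_2=\mu(|\delta_{ik}|^2),\qquad\Theta=\Gamma_1+\Gamma_2+\Psi^2+|P|^2 .
\end{gather*}
Our unit of error is
\[
\cE=\epsilon\,\Theta+n^{-9/10},\qquad\text{where}\quad\epsilon=q^{-1}+p+n^{-1/10}\to0 .
\]
Note that $n^{-1/2}\Theta^{1/2}\le\cE$, that $\iota\le|\im m|+\rho$, and that $\mu(\iota)\le4|\im m|$. If $\Lambda\le M$, then
\begin{equation}\label{eq:basic}
\gamma=O(q^{-1}),\qquad P=1+m(z+m)+O(d^{-1}),\qquad Y\lesssim1,\qquad\mu(Y^2)\lesssim\Theta .
\end{equation}

\subsection{The effect of one switching}
For a switching $U$, the centered entries of the new graph that we need are
\[
X=q(\wt G_{ij}-\wt\gamma)\qquad\text{and}\qquad X'=\wt G_{ii}-\wt m .
\]

\begin{lemma}\label{lem:switch}
Suppose that $\Lambda\le M$ and that $U$ is a switching.
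\begin{enumerate}[(a)]
\item We have $|\tr(\xi G^2)|\lesssim\iota/\eta$ and
\[
\Delta m=-\frac{\tr(\xi G^2)}{nq}+O\Bigl(\frac{\iota}{q^2n\eta}\Bigr),\qquad\text{so that}\qquad|\Delta m|\lesssim\frac{\iota}{qn\eta}.
\]
\item For all vertices $x,y$ we have $|\Delta G_{xy}|\lesssim1/q$ and $\av{|\Delta G_{xy}|}\lesssim n^{-1/10}/q$. Also, $|\Delta\Theta|\lesssim n^{-1/10}/q$.
\item We have $X=qG_{ij}+O(Y)$ and $X'=\delta_{ii}+O(Y/q)$. More precisely,
\begin{equation}\label{eq:X}
X=qG_{ij}-P-m(\delta_{ii}+\delta_{jj}-G_{il}-G_{jk})-B+\frac{T(\delta)}q+O\Bigl(\frac{|P|+\rho^2}{q}+|\Delta m|\Bigr),
\end{equation}
where $T$ is a linear functional whose coefficients are bounded and do not depend on $U$, and
\[
B=(\delta_{ii}-G_{il})(\delta_{jj}-G_{jk})+(G_{ij}-\delta_{ik})(G_{ij}-\delta_{jl}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The resolvent identity $q(\wt G-G)=-G\xi\wt G$ gives
\[
q\,\Delta G_{xy}=-\sum_{a,b\in U}G_{xa}\bigl[\xi(I+G_U\xi/q)^{-1}\bigr]_{ab}G_{by},
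\]
and the matrix in brackets is $\xi+O(1/q)$. Part (a) follows by taking the trace, since $|(G^2)_{ab}|\le\iota/\eta$ for $a,b\in U$ by \eqref{eq:ward}.

We also get $|\Delta G_{xy}|\lesssim q^{-1}\sum_{a\in U}(|G_{xa}|^2+|G_{ya}|^2)$. By \eqref{eq:ward}, the average of this bound is $O(1/(qn\eta))$, whether we average over $U$, over $x=y$, or over the edges $xy$. The edges added and removed contribute $O(1/(nd))$ to $\Delta\Gamma_2$, and the changes in $\gamma$, $P$ and $\Psi^2$ are $O(|\Delta m|)$. This proves (b).

For (c), let $T_0=mI+\gamma\sigma$ and $T_1=mI+\gamma\tau$, so that $T_1-T_0=\gamma\xi$. Since $(\sigma+\tau)\xi=0$ and $\sigma\tau\xi=-\xi$, we have $T_0\xi T_1=(m^2-\gamma^2)\xi$. Define $Z$ by
\[
\wt G_U=T_1+\delta+Z/q .
\]
Substituting this and $G_U=T_0+\delta$ into $q(\wt G_U-G_U)=-G_U\xi\wt G_U$ gives the exact identity
\[
(I+G_U\xi/q)Z=-P\xi-\delta\xi T_1-T_0\xi\delta-\delta\xi\delta .
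\]
In particular, $Z=O(|P|+\rho)$. We have $X=qG_{ij}+Z_{ij}-q\Delta\gamma$ and $X'=\delta_{ii}+Z_{ii}/q-\Delta m$, with $q\Delta\gamma=O(|\Delta m|)$. This proves the first two claims.

Next, $(I+G_U\xi/q)^{-1}=(I+T_0\xi/q)^{-1}+O(\rho/q)$. The matrices $(I+T_0\xi/q)^{-1}-I$, $T_0-mI$ and $T_1-mI$ are $O(1/q)$ and do not depend on $U$. Hence
\[
Z_{ij}=-P-m(\delta\xi+\xi\delta)_{ij}-(\delta\xi\delta)_{ij}+T(\delta)/q+O\bigl((|P|+\rho^2)/q\bigr)
\]
with $T$ as described. Writing out the entries gives \eqref{eq:X}.
\end{proof}

By part (b), a switching applied to a graph in $\Omega_M$ produces a graph in $\Omega_{M+1}$. So if $F$ vanishes outside $\Omega_M$, all of these estimates hold whenever $\Delta F\ne0$.

\subsection{Averages over switchings}
Let $\bar g=\tr(\bar AG)/(n\bar d)$ be the mean of $G$ over the non-edges.

\begin{lemma}\label{lem:averages}
The following hold on $\Omega_M$.
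\begin{enumerate}[(a)]
\item If $f$ depends only on $(i,k)$, then $\av f=\mu(f)+O\bigl(n^{-1}\mu(|f|^2)^{1/2}\bigr)$. If $f$ depends only on $(i,j)$, then
\[
\av f=\frac1{n\bar d}\sum_{i,j}\bar A_{ij}f(i,j)+O\bigl((nd)^{-1/2}\mu(|f|^2)^{1/2}\bigr).
\]
\item We have $\mu(\delta_{ik})=\bar g=O(q/n)$. The averages $\av{\delta_{ii}}$ and $\av{G_{il}}$ are $O(\cE)$, and both $q\av{\delta_{ik}}$ and $q\av{G_{ij}}$ equal $q\bar g+O(\cE)$.
\item We have $\mu(\rho^2\1_{\{U\text{ not a switching}\}})\lesssim\cE$. Consequently, $\av f=\mu(f)+O(\cE)$ whenever $|f|\lesssim\rho^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrices $A$ and $\bar A$ have eigenvalues $d$ and $\bar d$ on $\1$, and norm $O(q)$ on $\1^\perp$. So a product of $r$ of them is a multiple of $J$ plus a remainder of Hilbert--Schmidt norm $O(n^{1/2}q^r)$.

(a) The number of switchings with given $(i,k)$ is $A_{ik}(\bar AA\bar A)_{ik}$, and the number with given $(i,j)$ is $\bar A_{ij}(A\bar AA)_{ij}$. The multiples of $J$ in these two products are $d\bar d^{\,2}J/n$ and $d^2\bar dJ/n$, which give the main terms. The Cauchy--Schwarz inequality applied to the remainders gives the errors.

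(b) From $A=p(J-I)+qH$, $\bar A=(1-p)(J-I)-qH$ and $HG=I+zG$, we get
\begin{equation}\label{eq:AG}
\begin{split}
(AG)_{xx}&=q(1+zG_{xx})-p(z^{-1}+G_{xx}),\\
(\bar AG)_{xx}&=-q(1+zG_{xx})-(1-p)(z^{-1}+G_{xx}).
\end{split}
\end{equation}
Averaging over $x$ shows that $\bar g=O(q/n)$ and that $\mu(G_{ik})-\bar g=q(1+zm)(1/d+1/\bar d)=\gamma$. The claims for $\delta_{ii}$, $\delta_{ik}$ and $G_{ij}$ now follow from (a).

The number of switchings with given $(i,l)$ is $(A\bar A)_{il}^2$. Write $A\bar A=d\bar dJ/n+R$, where $\|R\|_{\HS}\lesssim n^{1/2}d$. The entries of $A\bar A$ lie in $[0,d]$, so this number is $(d\bar d/n)^2+O(d|R_{il}|)$. Therefore $\av{G_{il}}=-1/(nz)+O(n^{-1/2}\Psi)=O(\cE)$.

(c) By symmetry, it suffices to consider the frames with $(A+I)_{ij}=1$. Given either edge of the frame, this event has probability $(d+1)/n$. So the entries of $\delta$ other than the cross entries contribute $O(p\,\Theta)$.

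A cross entry contributes $n^{-2}\sum_{x,y}|G_{xy}|^2W_{xy}$, where $W=(A+I)(A/d)^r$ and $r\in\{0,1,2\}$. For $r=0$ this is $O(n^{-1}+p(|\gamma|^2+\Gamma_2))=O(\cE)$. For $r\ge1$, the matrix $W-(d+1)J/n$ has Hilbert--Schmidt norm $O(n^{1/2})$. Since $\Lambda\le M$, the contribution is then $O(p\Psi^2+n^{-1/2}\Psi)=O(\cE)$.
\end{proof}

\section{The self-consistent equation and the variance bound}\label{sec:two}

Both results of this section hold for an arbitrary weight $F$, with constants that do not depend on $F$.

\begin{prop}[Self-consistent equation]\label{prop:sce}
If $F$ is a complex function of the graph that vanishes outside $\Omega_M$, then
\[
\E\Bigl[\Bigl(P+\frac{m'}{n}\Bigr)F\Bigr]=\E\av{X\Delta F}+O\Bigl(\E\Bigl[\Bigl(\frac{|P|}q+\cE\Bigr)|F|\Bigr]\Bigr).
\]
\end{prop}

\begin{proof}
Applying \eqref{eq:exchange} to $q\delta_{ik}F$ gives $\E[\av{q\delta_{ik}-X}F]=\E\av{X\Delta F}$. We evaluate $\av{q\delta_{ik}-X}$ on $\Omega_M$ using \eqref{eq:X}. By Lemma~\ref{lem:averages}(b) and symmetry, the averages of $q(\delta_{ik}-G_{ij})$, of $\delta_{ii}+\delta_{jj}-G_{il}-G_{jk}$, and of $T(\delta)/q$ are all $O(\cE)$. Also $\av{|\Delta m|}\lesssim\Psi^2/q$ and $\av1=1+O(1/n)$. With Lemma~\ref{lem:averages}(c), this gives
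\[
\av{q\delta_{ik}-X}=P+\mu(B)+O(|P|/q+\cE).
\]
To compute $\mu(B)$, we use the independence of the two edges and $G\1=-\1/z$. The terms $\delta_{ii}\delta_{jj}$, $\delta_{ii}G_{jk}$ and $G_{il}\delta_{jj}$ have mean zero. The terms $G_{ij}\delta_{jl}$ and $\delta_{ik}G_{ij}$ have mean $-\bar g/(nz)$, and $\delta_{ik}\delta_{jl}$ has mean $\bar g^2$. These are all $O(1/n)$. Splitting off the eigenvector $\1$,
\[
\mu(G_{il}G_{jk})=\frac{\tr(AGAG)}{n^2d^2}=O\bigl(n^{-2}+\Psi^2/d\bigr).
\]
The remaining term is $\mu(G_{ij}^2)=n^{-2}\tr G^2=m'/n$.
\end{proof}

\begin{prop}[Variance bound]\label{prop:var}
If $F\ge0$ vanishes outside $\Omega_M$, then
\[
\E[\Theta F]\lesssim\E\bigl[(\Psi^2+|P|^2+n^{-9/10})F\bigr]+q\,\E\av{Y^2|\Delta F|}.
\]
\end{prop}

\begin{proof}
We start with $\Gamma_2$. By Lemma~\ref{lem:averages}(a), $\Gamma_2=\av{|\delta_{ik}|^2}+O(1/n)$. By \eqref{eq:exchange}, $\E\av{|\delta_{ik}|^2F}=q^{-2}\E\av{|X|^2\wt F}$. Since $X=qG_{ij}+O(Y)$, we obtain
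\begin{equation}\label{eq:G2}
\E[\Gamma_2F]\lesssim\E[(\Psi^2+\cE)F]+\E\av{Y^2|\Delta F|}.
\end{equation}

For $\Gamma_1$, we apply \eqref{eq:exchange} to $q\delta_{ik}\overline{\delta_{ii}}F_1$, where $F_1=\overline{(z+m)}F$. This gives
\begin{equation}\label{eq:exch2}
\E\bigl[\av{q\delta_{ik}\overline{\delta_{ii}}-X\overline{X'}}F_1\bigr]=\E\av{X\overline{X'}\Delta F_1}.
\end{equation}
By \eqref{eq:AG}, the entries $(AG)_{ii}$ and $(\bar AG)_{ii}$ are affine functions of $\delta_{ii}$, which has mean zero. Lemma~\ref{lem:averages}(a) therefore shows that on $\Omega_M$,
\begin{align*}
q\av{\delta_{ik}\overline{\delta_{ii}}}&=\frac{q(qz-p)}{d}\,\Gamma_1+O(\cE)=z\Gamma_1+O(\cE),\\
q\av{G_{ij}\overline{\delta_{ii}}}&=-\frac{q(qz+1-p)}{\bar d}\,\Gamma_1+O(\cE)=O(\cE).
\end{align*}
From Lemma~\ref{lem:switch}(c),
\[
X\overline{X'}=\bigl(qG_{ij}-m\delta_{ii}-G_{ii}\delta_{jj}-\delta_{ik}\delta_{jl}\bigr)\overline{\delta_{ii}}
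+O\bigl((|P|+|G_{ij}|+|G_{il}|+|G_{jk}|+Y/q)\,Y\bigr).
\]
By Lemma~\ref{lem:averages}(c), the averages of $G_{ii}\overline{\delta_{ii}}\delta_{jj}$ and $\delta_{ik}\overline{\delta_{ii}}\delta_{jl}$ are $O(\cE)$, because $\mu(\delta_{jj})=0$ and $\mu(\delta_{jl})=O(\epsilon)$. Hence
\[
\av{q\delta_{ik}\overline{\delta_{ii}}-X\overline{X'}}=(z+m)\Gamma_1+O\bigl(\cE+(\Psi+|P|)\Theta^{1/2}\bigr).
\]
On the right side of \eqref{eq:exch2}, we have $|XX'|\lesssim qY^2$ and $|\Delta F_1|\lesssim|\Delta F|+n^{-1/10}F/q$. Thus
\begin{equation}\label{eq:G1}
\E\bigl[|z+m|^2\Gamma_1F\bigr]\lesssim\E\bigl[\bigl(\cE+(\Psi+|P|)\Theta^{1/2}\bigr)F\bigr]+q\,\E\av{Y^2|\Delta F|}.
\end{equation}
If $|P|\le1/2$, then $|z+m|\gtrsim1$ by \eqref{eq:basic}, and otherwise $\Gamma_1\lesssim|P|^2$. So $\Gamma_1\lesssim|z+m|^2\Gamma_1+|P|^2$ in either case. We now add \eqref{eq:G2} and \eqref{eq:G1}. The term $\epsilon\,\Theta$ is absorbed into the left side, as is the term with $\Theta^{1/2}$ after an application of Young's inequality.
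\end{proof}

\section{Bounds on the resolvent entries}\label{sec:apriori}

\begin{prop}\label{prop:apriori}
Fix $L\ge2$ and $K$. With probability at least $1-n^{-K}$, we have $\Lambda(z)\le L+4$ for all $z\in\cD_L$.
\end{prop}

For slowly growing $d$, we show that $\Lambda$ is very unlikely to lie in $(L+3,L+4]$, and we conclude by continuity. Both of the following lemmas use a nested sequence of events, each of which is much less likely than the next. In both, we fix $L$, $M$ and a positive integer $K$, we put $N=100(K+1)$, and we let $z\in\cD_L$.

\begin{lemma}\label{lem:global}
We have $\P[\Lambda\le M,\ \Theta\ge n^{-1/30}]\le n^{-K}$.
\end{lemma}

\begin{proof}
By \eqref{eq:norm}, choose $M'\ge M+2N+3$ with $\P[\|H\|>M']\le n^{-K-3}$. Let $F\ge0$ vanish outside $\Omega_{M'}$. On that event $\Psi^2\lesssim n^{-1/10}$, $|X|\lesssim q$ and $|\Delta P|\lesssim n^{-1/10}/q$. So Proposition~\ref{prop:sce} with the weight $\overline PF$ gives
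\[
\E[|P|^2F]\lesssim\E[(\epsilon\,\Theta+n^{-1/10})F]+q\,\E\av{|\Delta F|}.
\]
Combining this with Proposition~\ref{prop:var}, we get
\begin{equation}\label{eq:iso}
\E[\Theta F]\lesssim n^{-1/10}\,\E F+q\,\E\av{|\Delta F|}.
\end{equation}

We need a version of $\Lambda$ that most switchings barely change. Let
\[
\Lambda_*=\log_n\sum_{x,y}n^{|G_{xy}|}\in[\Lambda,\Lambda+2],
\]
and let $\pi_{xy}$ be the probability weights proportional to $n^{|G_{xy}|}$. When $\Lambda$ is bounded, Lemma~\ref{lem:switch}(b) and the mean value theorem give $|\Delta\Lambda_*|\lesssim1/q$ and $|\Delta\Lambda_*|\le n^{O(1/q)}\sum_{x,y}\pi_{xy}|\Delta G_{xy}|$. Hence $q\av{|\Delta\Lambda_*|}\le n^{-1/10+o(1)}$.

Let $\psi(x)=\min(1,\max(x,0))$. For $0\le t\le N$, define
\[
F_t=\psi(M+3+2t-\Lambda_*)\,\psi(n^{1/25}\Theta-2N+2t),\qquad\cB_t=\{F_t=1\}.
\]
Let $t<N$. Where $F_t\ne0$ we have $\Theta\ge n^{-1/25}$. A switching changes $\Lambda_*$ and $n^{1/25}\Theta$ by $o(1)$, so $F_t$ and $\Delta F_t$ vanish outside $\cB_{t+1}$. On $\cB_{t+1}$ we have $q\av{|\Delta F_t|}\le n^{1/25-1/10+o(1)}$.

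Apply \eqref{eq:iso} to $F_t\1_{\{\|H\|\le M'\}}$. By \eqref{eq:exchange}, the changes of the indicator contribute $O(qn^{-K-3})$. Since $2/25-1/10=-1/50$, we find that
\[
\P[\cB_t]\le n^{-1/100}\,\P[\cB_{t+1}]+n^{-K-2}.
\]
Iterating gives $\P[\cB_0]\le n^{-K}$, and $\cB_0$ contains the event in the lemma.
\end{proof}

\begin{lemma}\label{lem:local}
Suppose that $d\le n^{1/200}$. Fix vertices $i$ and $x$, and let $W=\1_{\{i=x\}}+(z+m)G_{ix}$. Then
\[
\P\bigl[\Lambda\le M,\ \Theta\le n^{-1/30},\ |W|\ge(N+2)q^{-1/2}\bigr]\le n^{-K}.
\]
\end{lemma}

\begin{proof}
For $0\le t\le N$, let $\cC_t$ be the set of graphs with
\[
\Lambda\le M+t,\qquad\Theta\le(1+t)n^{-1/30},\qquad|W|\ge(N+2-t)q^{-1/2}.
\]
By Lemma~\ref{lem:switch}, every switching takes $\cC_t$ into $\cC_{t+1}$. Call a neighbor $k$ of $i$ \emph{atypical} if $|qG_{kx}+mG_{ix}|>q^{-1/2}$. The $(i,x)$ entry of $HG=I+zG$ gives
\[
W=\frac1{q^2}\sum_kA_{ik}(qG_{kx}+mG_{ix})+O(1/q),
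\]
so in every graph of $\cC_t$ the vertex $i$ has an atypical neighbor.

Call a switching $(i,k,j,l)$ of a graph in $\cC_{t+1}$ \emph{good} if the six numbers $G_{jx}$, $G_{lx}$, $G_{ij}$, $G_{jk}$, $\delta_{jj}$, $\delta_{jl}$ all have modulus at most $q^{-2}$. For each $k$, Markov's inequality and \eqref{eq:ward} show that this fails for a fraction $O(q^4n^{-1/30})$ of the edges $(j,l)$. So $O(nd^4n^{-1/30})$ of the switchings starting at $i$ are not good. For a good switching, the resolvent identity reads
\[
q\wt G_{jx}=qG_{jx}-(G_{ij}-G_{jl})(\wt G_{jx}-\wt G_{kx})-(G_{jj}-G_{jk})(\wt G_{ix}-\wt G_{lx}).
\]
Here $qG_{jx}$, $G_{ij}-G_{jl}$, $\wt G_{lx}$ and $G_{jj}-G_{jk}-\wt m$ are all $O(1/q)$. Thus $q\wt G_{jx}+\wt m\wt G_{ix}=O(1/q)$, and the new neighbor $j$ of $i$ is not atypical in $\wt A$.

Now take a graph in $\cC_t$ and an atypical neighbor $j$ of $i$. There are at least $nd-2d(d+1)\ge nd/2$ switchings of the form $(i,j,k,l)$. Each leads to a graph in $\cC_{t+1}$ for which the reverse switching $(i,k,j,l)$ is not good. Counting these pairs in both ways gives
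\[
|\cC_t|\lesssim d^3n^{-1/30}|\cC_{t+1}|,\qquad\text{and so}\qquad|\cC_t|\le n^{-1/100}|\cC_{t+1}|.
\]
Hence $\P[\cC_0]\le n^{-N/100}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
As $|\partial_zG_{xy}|\le n^2$, we can work on a grid in $\cD_L$ of mesh $n^{-3}$, and take a union bound.

First suppose that $d\le n^{1/200}$. Apply the two lemmas with $M=L+4$ and a larger value of $K$. With probability at least $1-n^{-K}$, at every grid point where $\Lambda\le L+4$ we have $P=o(1)$ and $W=o(1)$ for all $i,x$. Then \eqref{eq:basic} gives $m(z+m)=-1+o(1)$. It follows that $|m|\le|z|+1+o(1)$ and, on multiplying $W$ by $m$, that $G_{ix}=m\1_{\{i=x\}}+o(1)$. So $\Lambda\le L+3$ at such points. Since $\Lambda\le1$ when $\eta=1$, moving toward the real axis along the grid proves the claim.

For $d\ge n^{1/200}$ we use the local law \cite[Theorem~4.1]{He}. Let $q_0=\sqrt{d(n-d)/n}$, and let $G^\circ(\zeta)$ be $(A/q_0-\zeta)^{-1}$ compressed to $\1^\perp$. That theorem implies that for $n^{1/200}\le d\le n/2$, for every sufficiently small fixed $c>0$, and uniformly for $|\re\zeta|\le1/c$ and $n^{-1+c}\le\im\zeta\le1/c$, we have $\max_{x,y}|G^\circ_{xy}(\zeta)|\le1+o(1)$ with probability $1-O(n^{-K'})$ for every $K'$. Since
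\[
G(z)=\frac q{q_0}\,G^\circ\Bigl(\frac{qz-p}{q_0}\Bigr)-\frac{J}{nz}
\]
and $q/q_0\to1$, we get $\Lambda\le2$.
\end{proof}

\section{The spectral edge}\label{sec:edge}

Let $\Omega$ be the event that $\|H\|\le L$ and that $\Lambda\le L+4$ throughout $\cD_L$. By \eqref{eq:norm} and Proposition~\ref{prop:apriori}, we can make $\P[\Omega^c]$ smaller than any fixed power of $n$ by taking $L$ large. Every random variable below is bounded by a power of $n$ that does not depend on $L$. We apply Propositions~\ref{prop:sce} and~\ref{prop:var} to weights $F\1_\Omega$. By \eqref{eq:exchange}, for large $L$ the terms in which $A$ or $\wt A$ lies outside $\Omega$ contribute $O(n^{-2})$. We omit these terms, and we state pointwise estimates on $\Omega$.

Let $v$ be a unit eigenvector of $H$ with eigenvalue $h$, where $|h|\ge1$. On $\Omega$ we have $v_x^2\le\eta\im G_{xx}(h+\ii\eta)\lesssim n^{-9/10}$, by taking $\eta=n^{-9/10}$. For $z\in\cD_L$ with $|\re z|\ge3/2$, the eigenvalues in $(-1,1)$ contribute $O(\eta)=O(|\im m|)$ to $\im G_{xx}(z)$. So for such $z$, the spectral decomposition gives
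\begin{equation}\label{eq:deloc}
\iota\lesssim n^{1/10}|\im m| .
\end{equation}

\subsection{Moment bounds}
Fix $C_0\ge1$ and a sign $\vs$. Let $z=\vs(2+wn^{-2/3})$, where
\[
C_0^{-1}\le\im w\le C_0,\qquad-C_0\le\re w\le C_0n^{2/3}.
\]
Write $y=\im s^\vs(w)=n^{1/3}|\im m|$, so that $\Psi^2\lesssim n^{-2/3}y$. We complete the square in $P$, which is quadratic in $m$. Let
\[
\kappa=\frac D{D-1}-\frac{z^2}D,\qquad S=\vs n^{1/3}\Bigl(\kappa m+\frac{D-2}{2D}z\Bigr),\qquad b=w+\frac{w^2}{4n^{2/3}},\qquad Q=S^2-b .
\]
Expanding both sides shows that
\begin{equation}\label{eq:square}
n^{2/3}P=\frac{D-1}{D\kappa}\,Q=(1+O(1/d))\,Q .
\end{equation}
Let $V=(1+|Q|^2)^{1/2}$.

We have $\re\kappa=1+o(1)$, $|\im\kappa|\lesssim\eta/d$, and $\eta|m|\le(\eta|\im m|)^{1/2}$. These imply that $\im S\ge y/2$. Every $S$ in the upper half-plane satisfies $|S|\im S\le\dist(S^2,[0,\infty))$. Moreover, $\dist(b,[0,\infty))\lesssim1$ and $|b|\asymp|w|$. Therefore $|S|y\lesssim V$, and
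\begin{equation}\label{eq:SV}
y\lesssim V^{1/2},\qquad|S|\lesssim|w|^{1/2}+V^{1/2},\qquad(|S|+|w|^{1/2})\,y\lesssim V .
\end{equation}
By Lemma~\ref{lem:switch}(a) and \eqref{eq:deloc},
\begin{equation}\label{eq:slow}
|\Delta S|+|\Delta s^\vs(w)|\lesssim\frac\iota q\lesssim\frac{n^{-1/5}y}{q},\qquad
|\Delta Q|\lesssim\frac{|S|\iota}{q}\lesssim\frac{n^{-1/5}V}{q}.
\end{equation}

Put $\cN=n^{2/3}\Theta$. Suppose that $F\ge1$ is polynomially bounded and that $|\Delta F|\lesssim n^{-1/5}F/q$. Then the last term in Proposition~\ref{prop:var} is absorbed into the left side, and we get
\begin{equation}\label{eq:varedge}
\E[\cN F]\lesssim\E\bigl[(1+y+|P|V)F\bigr].
\end{equation}
By \eqref{eq:slow}, this applies to every fixed nonnegative power of $V$.

\begin{lemma}\label{lem:moments}
For every fixed $r\ge2$, we have $\E V^r\lesssim(1+|w|)^{r/4}$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:sce} with $F=\overline QV^{r-2}$. By \eqref{eq:slow} and $|X|\lesssim qY$, we have $|X\Delta F|\lesssim|S|V^{r-2}Y\iota$. Since $\iota\le|\im m|+\rho$, we also have $\av{Y\iota}\lesssim n^{-2/3}(\cN+y^2)$. Multiplying by $n^{2/3}$ and using \eqref{eq:square},
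\[
\E V^r\lesssim\E\Bigl[\bigl(1+y+\epsilon\cN+V/q\bigr)V^{r-1}+|S|(\cN+y^2)V^{r-2}\Bigr].
\]
By \eqref{eq:SV}, both $yV^{r-1}$ and $|S|y^2V^{r-2}$ are $O(V^{r-1/2})$. As $|P|\lesssim1$, the bound \eqref{eq:varedge} gives
\[
\E[\epsilon\cN V^{r-1}]\lesssim\epsilon\,\E V^r\qquad\text{and}\qquad\E[\cN V^{r-3/2}]\lesssim\E V^{r-1/2}.
\]
Using $|P|\lesssim n^{-2/3}V$ instead, together with \eqref{eq:SV}, it gives
\[
|w|^{1/2}\,\E[\cN V^{r-2}]\lesssim|w|^{1/2}\,\E V^{r-2}+\E V^{r-1}+n^{-1/3}\,\E V^r .
\]
Altogether, $\E V^r\lesssim o(1)\E V^r+\E V^{r-1/2}+|w|^{1/2}\E V^{r-2}$. Young's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growing}(b)]
Choose $C_0$ with $\P[\|H\|>C_0]\le n^{-K}$. Let $u\le C_0n^{2/3}$ be a positive integer, and take $w=u+\ii$. If $\nu^\vs$ has a point in $[u,u+1]$, then $y\ge1/2$, and so $V\gtrsim u^{1/2}$ by \eqref{eq:SV}. By Lemma~\ref{lem:moments} and Markov's inequality, this has probability $O(u^{-r/4})$. Take $r=4K+4$, sum over $u$ and over both signs, and recall that $\cA\to1$.
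\end{proof}

\subsection{Proof of Proposition~\ref{prop:loop}}
Write $s=s^\vs$ and $z=\vs(2+w_1n^{-2/3})$, and let
\[
F=\phi\prod_{t=2}^rs(w_t).
\]
This is a smooth function of finitely many values $s_\alpha=s^{\vs_\alpha}(w_\alpha')$ and does not involve their conjugates, provided that we list each point of $g$ together with its complex conjugate. These values are the $s(w_t)$, for which $\vs_\alpha=\vs$, and those that enter $\phi$, for which $\vs_\alpha=-\vs$. We include $s(w_1)$ in the list as well. A subscript $\alpha$ on any other quantity means that it is evaluated at $z_\alpha=\vs_\alpha(2+w'_\alpha n^{-2/3})$, and quantities without a subscript are evaluated at $z$. The bounds of the last subsection apply at every $z_\alpha$, by conjugation if necessary.

For bounded $w$ we have $S=\kappa\,s^\vs(w)+O(n^{-1/3})$, because $\kappa=1/\cA+O(n^{-2/3})$ and $(D-1)/(\cA(D-2))=(D-2)/D$. So by Lemma~\ref{lem:moments} and \eqref{eq:SV},
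\[
R=1+\sum_\alpha|s_\alpha|^2
\]
has bounded moments of all orders. In particular, $\E\im s^\vs(\ii)=O(1)$. By \eqref{eq:slow}, we may apply \eqref{eq:varedge} with the weight $R^r$. It shows that
\[
\Xi=R^r\sum_\alpha(1+\cN_\alpha+y_\alpha^2)\qquad\text{satisfies}\qquad\E\,\Xi=O(1).
\]
We call a term \emph{negligible} if its expectation is $o(n^{-2/3})$, as is the case for $o(n^{-2/3})\Xi$.

We apply Proposition~\ref{prop:sce} to $F$. Its error term is negligible. On its left side, \eqref{eq:square} gives
\begin{equation}\label{eq:left}
P+\frac{m'}n=n^{-2/3}\bigl(s(w_1)^2-w_1+s'(w_1)+o(1)R\bigr).
\end{equation}
It remains to evaluate $\av{X\Delta F}$. By Lemma~\ref{lem:switch}(a),
\[
\Delta s_\alpha=-\frac{\vs_\alpha}{q}\,\beta_\alpha+O\Bigl(\frac{\iota_\alpha}{q^2}\Bigr),\qquad\text{where}\quad
\beta_\alpha=n^{-2/3}\tr(\xi G_\alpha^2)=O(\iota_\alpha).
\]
The first two derivatives of $F$ in the variables $s_\alpha$ are $O(R^r)$, and $\iota_\alpha\lesssim1$. Taylor's formula and $X=qG_{ij}+O(Y)$ therefore give
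\[
X\Delta F=-\sum_\alpha\vs_\alpha\frac{\partial F}{\partial s_\alpha}\,G_{ij}\beta_\alpha+O\Bigl(\frac{R^r}{q}\,Y\sum_\alpha\iota_\alpha\Bigr).
\]
The average of the last term is $O(q^{-1}n^{-2/3}\Xi)$, which is negligible. By Lemma~\ref{lem:averages}(c) and the Cauchy--Schwarz inequality,
\[
\av{G_{ij}\beta_\alpha}=\mu(G_{ij}\beta_\alpha)+O\bigl(\cE^{1/2}\mu(\iota_\alpha^2)^{1/2}\bigr),
\]
and this error contributes $O(\epsilon^{1/2}n^{-2/3}\Xi)$. Next,
\[
\beta_\alpha=2n^{-2/3}\bigl[(G_\alpha^2)_{ij}+(G_\alpha^2)_{kl}-(G_\alpha^2)_{ik}-(G_\alpha^2)_{jl}\bigr].
\]
Since $G\1=-\1/z$, the last two entries contribute $O(1/n)$ to $\mu(G_{ij}\beta_\alpha)$. The second contributes
\[
2n^{-2/3}\,\frac{\tr(GAG_\alpha^2A)}{n^2d^2}=O\bigl(n^{-2}+\Psi\Psi_\alpha/d\bigr),
\]
where we used $\|G_\alpha^2\|_{\HS}\lesssim n^{5/3}\Psi_\alpha$. Up to negligible terms, we are left with the first entry:
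\begin{equation}\label{eq:right}
\av{X\Delta F}=-2n^{-2/3}\sum_\alpha\frac{\partial F}{\partial s_\alpha}\,\frac{\vs_\alpha\tr(GG_\alpha^2)}{n^2}.
\end{equation}

If $\vs_\alpha=-\vs$, every eigenvalue $h$ of $H$ is at distance at least $1$ from $z$ or from $z_\alpha$. Hence
\[
\frac{|\tr(GG_\alpha^2)|}{n^2}\le\frac1{n^2}\sum_h\bigl(|h-z_\alpha|^{-2}+|h-z|^{-1}\bigr)\le\Psi_\alpha^2+n^{-1/2}\Psi=o(1),
\]
and these terms are negligible too. If $s_\alpha=s(w_t)$ with $t\ge2$, then
\[
\frac{\vs\tr(GG_\alpha^2)}{n^2}=\int\frac{d\nu^\vs(x)}{(x-w_1)(x-w_t)^2}=\partial_{w_t}\frac{s(w_1)-s(w_t)}{w_1-w_t}.
\]
Inserting \eqref{eq:left} and \eqref{eq:right} into Proposition~\ref{prop:sce} and multiplying by $n^{2/3}$ gives $\E[\phi\,\cL_r(s)]=o(1)$. All of the estimates are uniform for $w_1,\dots,w_r$ in a compact subset of $\CC\setminus\RR$.\qed

\end{document}
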